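\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\mathcal{H}om}

\title[Normal bundles of Brill--Noether curves]{Stability of normal bundles of Brill--Noether curves in a linear range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study subbundles of the normal bundle of a curve through systems of vector spaces on a graph. We prove that a general Brill--Noether curve of genus at least two in $\PP^r$ has stable normal bundle once its degree exceeds an absolute constant times $r$. This is the conjecture of Coskun, Larson and Vogt in that range.
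\end{abstract}

\maketitle

\section{Introduction}

Let $\rho=g-(r+1)(g-d+r)$. When $\rho\geq 0$, the nondegenerate curves of degree $d$ and genus $g$ in $\PP^r$ with general moduli belong to a single irreducible family, the Brill--Noether curves. I.~Coskun, E.~Larson and I.~Vogt conjectured that for $g\geq 2$ the general such curve has stable normal bundle, with finitely many exceptions $(d,g,r)$ in all (\cite[Conj.~1.1]{CLV1} and \cite[Conj.~5.24]{CLV3}).

The cases $r=3$ and $r=4$ are classified in \cite{CLV1} and \cite{CJL}, and semistability for canonical curves of genus at least $7$ is proved in \cite{CLV2}. For arbitrary $r$ the closest result to ours is due to Coskun and G.~Smith \cite{CS}. They prove semistability when $g\geq\lceil 5r/2\rceil r(r-1)$ or when $d$ exceeds an explicit function of $g$ and $r$, and stability under slightly stronger bounds. So each $r$ has finitely many exceptions. X.~Liu \cite{Li} has recently studied the problem with $g$ fixed and $r$ varying.

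In this paper we prove the conjecture for all $g\geq 2$ and all $d\geq Kr$, where $K$ is an absolute constant (Theorem \ref{Main}). The main step replaces the cubic bound on the genus by a linear one, with no condition on the degree beyond $\rho\geq0$ (Theorem \ref{Genus}). It also bounds the degree of every subbundle. Since every nondegenerate curve has $d\geq r$, the remaining degrees lie within a constant factor of the least possible. We do not settle the conjecture for $d<Kr$.

The method has a parallel in work of G.~Fl{\o}ystad and H.~Lohne \cite{FL}, who treat vector spaces on the vertices and edges of a graph as an analogue of a bundle on a curve. There the degree is a sum of local dimensions, and Riemann--Roch is a count over vertices and edges. Their Clifford inequality rests on the fact that a new cycle raises the local dimension in at least two places. We go in the other direction. A subbundle of the normal bundle specializes to a similar system on the dual graph of a nodal curve, as in the theory of graph curves \cite{BE}. Any degree which the system gains on a line joining two components must show up as a local dimension at \emph{both} ends of the line. After passing to multigraded subsheaves these local dimensions become cardinalities of sets, and stability follows from an isoperimetric inequality in a graph.

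\medskip
Section \ref{Prelim} recalls facts on Brill--Noether curves and their normal bundles. In Section \ref{Systems} we introduce systems and prove the two local estimates on which the paper rests. Section \ref{Degree} treats curves with $d\geq g+20r$. In the last Section \ref{LargeGenus} we treat curves of large genus and deduce the main theorem.

\section{Preliminaries}\label{Prelim}

We work over $\mathbb{C}$. Let $\PP^r$ be the space of lines in a vector space $V$. We use the same letter for a point and for a vector spanning it. Put $n=r-1$ and $[n]=\{1,\dots,n\}$. For $0<k<n$ put
\[ \kappa=\min(k,n-k). \]

For $\rho\geq0$ the space of stable maps of degree $d$ and genus $g\geq 2$ has exactly one component which dominates $\overline{M}_g$ and whose general member is nondegenerate (\cite{Gi}, \cite{FuL}, \cite{EH}). Its members are the {\it Brill--Noether curves}. The following way of building them goes back to \cite{Se}.

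\begin{lemma}\label{Attach}
A nondegenerate stable map $f:X\to\PP^r$ with $H^1(f^*T_{\PP^r})=0$ is a Brill--Noether curve. This vanishing is preserved when we attach a rational normal curve at no more than $r+2$ points, a line at no more than two points, or any smooth rational curve at one point.
\end{lemma}

\begin{proof}
By the vanishing, $f$ extends over every deformation of $X$. For the second statement we need $H^1(T_{\PP^r}|_R(-S))=0$, where $R$ is the new component and $S$ is its set of nodes. The bundle $T_{\PP^r}|_R$ is $\cO(r+1)^r$ in the first case, $\cO(2)\oplus\cO(1)^{r-1}$ in the second, and globally generated in the third.
\end{proof}

\subsection{Normal bundles}
Let $X\to\PP^r$ be an unramified map from a connected nodal curve of degree $d$ and genus $g$. Its normal bundle is locally free and varies flatly in families. Let $\cN_X$ be the normal bundle twisted by $\cO_{\PP^r}(-1)$. It has rank $n$ and slope
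\[ \mu=\frac{2d+2g-2}{n}. \]
By the Euler sequence each $v\in V$ gives a section $\sigma_v$ of $\cN_X$.

Let $Y$ be a smooth component of $X$. By \cite[Cor.~3.2]{HH}, the bundle $\cN_X|_Y$ is obtained from $\cN_Y$ by adjoining the local section $\sigma_w/t$ at each node $x$. Here $t$ is a local parameter of $Y$ at $x$, and $w\neq x$ is a point on the tangent line of the other branch. We call this the {\it modification at $x$ towards $w$}.

\begin{theorem}[{\cite[Thm.~1.3]{ALY}}]\label{Interp}
Let $r\geq 6$, and let $Z\subset\PP^r$ be a general nonspecial curve of genus $g\geq 0$ and degree $d\geq g+r$, with normal bundle $N$. For a general effective divisor $D$ of any degree, $H^0(N(-D))=0$ or $H^1(N(-D))=0$.
\end{theorem}

For $g=0$ this says that $\cN_Z$ is {\it balanced}: the degrees of its summands differ by at most one. For any $g$, take $D$ of degrees $\lceil\chi(N)/n\rceil$ and $\lfloor\chi(N)/n\rfloor$. The first bounds the slopes of subbundles and the second those of quotients. Hence every subbundle $F\subset\cN_Z$ of rank $k$ satisfies
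\begin{equation}\label{Near}
\deg F\leq \frac kn\deg\cN_Z+\kappa .
\end{equation}

\subsection{Rational normal curves}
Let $Y$ be a rational normal curve and let $\gamma_1,\dots,\gamma_n$ be distinct points on it. Then
\begin{equation}\label{Split}
\cN_Y=\bigoplus_{j=1}^n\cO(2\gamma_j)\,\sigma_{\gamma_j}.
\end{equation}
Indeed, $\sigma_{\gamma_j}$ vanishes doubly at $\gamma_j$. These sections are independent at any other point $x$, since $2x+\sum\gamma_j$ spans $\PP^r$. Both sides have degree $2n$, so they agree.

Let $\gamma_1,\dots,\gamma_{r+2}$ be points in linearly general position, scaled so that $\sum\gamma_u=0$. The rational normal curves through them are
\begin{equation}\label{Param}
t\longmapsto \sum_{u}\frac{\gamma_u}{t-t_u},
\end{equation}
for distinct numbers $t_u$; see \cite{Ka}. The tangent line at $\gamma_u$ passes through $\sum_{v\neq u}\gamma_v/(t_u-t_v)$. Choose disjoint pairs $\{u,u^*\}$ of indices and let $t_u-t_{u^*}\to0$ for each pair. We call this {\it pinching} the pairs. The formula shows two things.
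\begin{itemize}
\item[1.] The tangent line at $\gamma_u$ tends to the line $\gamma_u\gamma_{u^*}$.
\item[2.] The curve tends to the union of these lines and a rational normal curve of lower degree. The latter is given by \eqref{Param} for the points $\gamma_u+\gamma_{u^*}$ and the unpaired $\gamma_v$.
\end{itemize}

\section{Systems on a nodal curve}\label{Systems}

From now on the components of $X$ are smooth. They are the vertices of the dual graph, and the nodes are its edges. For $k$-dimensional subspaces $A,B$ of a vector space let $\dist(A,B)=k-\dim(A\cap B)$. This is a metric.

\begin{definition}
A {\it system} $F$ of rank $k$ on $X$ consists of a subbundle $F_Y\subset\cN_X|_Y$ of rank $k$ for each component $Y$. At a node $x\in Y\cap Y'$ put $\delta_x=\dist(F_Y|_x,F_{Y'}|_x)$. The {\it degree} of $F$ is
\[ \deg F=\sum_Y\deg F_Y-\sum_x\delta_x. \]
\end{definition}

This is $k$ times the adjusted slope of \cite[\S2]{CLV1}. The next statement is a quantitative form of \cite[Prop.~2.3]{CLV1}. Its proof resembles the count in the Riemann--Roch theorem of \cite{FL}.

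\begin{proposition}\label{RR}
Let $X$ be a Brill--Noether curve on which every system of rank $k$ has degree at most $b$. Then for the general Brill--Noether curve $C$ with the same invariants, every subbundle of $\cN_C$ of rank $k$ has degree at most $b$.
\end{proposition}

\begin{proof}
Given a system $F$, let $F^\sharp\subset\cN_X$ be the sheaf of sections which lie in $F_Y$ on each $Y$. The exact sequence
\[ 0\to F^\sharp\to\bigoplus_YF_Y\to\bigoplus_x\,(F_Y|_x+F_{Y'}|_x)\to0 \]
gives $\chi(F^\sharp)=\deg F+k(1-g)$.

Suppose the general $\cN_C$ has a subbundle of rank $k$ and degree $e$. By properness of the Quot scheme it has a flat limit in $\cN_X$. The limit has rank $k$ on each component, so it determines a system $F$, and it has finite colength in $F^\sharp$. Comparing Euler characteristics gives $e\leq\deg F$.
\end{proof}

\subsection{Lines}
Let $L$ be a line in $X$ with nodes $x_1,\dots,x_s$. Let $v_i\neq x_i$ be a point on the tangent line of the other branch at $x_i$, and assume that the $v_i$ are independent modulo $L$. Since $\cN_L$ is trivial,
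\[ \cN_X|_L=\Xi\oplus\cO^{n-s},\qquad \Xi=\bigoplus_i\cO(x_i)\,\sigma_{v_i}\cong\cO(1)^s. \]
Let $x=x_1$ and let $Y$ be the other component through $x$. For a system $F$ define the {\it local dimension}
\[ f_x=\dim\,(F_Y|_x\cap\Xi_x). \]
For $s=1$ the following lemma is the familiar double modification caused by a one-secant line, used in \cite{ALY} and \cite{CLV1}.

\begin{lemma}\label{Line}
We have $\deg F_L-\delta_x\leq f_x$. As a subspace of the fibre of $\cN_X|_Y$ at $x$, the space $\Xi_x$ is spanned by
\begin{equation}\label{Xi}
\sigma_w/t,\quad \sigma_{v_2},\ \dots,\ \sigma_{v_s},
\end{equation}
where $w\neq x$ is a point of $L$ and $t$ is a local parameter of $Y$.
\end{lemma}

\begin{proof}
The summands of $F_L$ have degree at most one. If $\varphi$ of them have degree one, then $\deg F_L\leq\varphi$ and their sum lies in $\Xi$. Its fibre at $x$ meets $F_Y|_x$ in dimension at least $\varphi-\delta_x$. This gives the inequality.

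The $\sigma_{v_i}$ are sections on all of $X$. So it remains to compare $\sigma_w/t$ on $Y$ with the generator of $\cO(x_1)\sigma_{v_1}$ on $L$. Choose affine coordinates $(t,z,y_1,\dots,y_{r-2})$ centred at $x$, with $v_1$ and $w$ the points at infinity of the first two axes. Then $L$ is the $z$-axis, and $Y$ is given by $z=a(t)$, $y_i=b_i(t)$, where $a$ and the $b_i$ vanish doubly at $0$. The ideal of $X$ is generated by $t(z-a(t))$ and the $y_i-b_i(t)$. The normal fields $\partial_z/t$ on $Y$ and $\partial_t/z$ on $L$ both take the value $1$ on the first generator and $0$ on the others. So they agree at $x$.
\end{proof}

\subsection{Multigraded subsheaves}
Fix a rational normal curve $Y$ and points $\gamma_1,\dots,\gamma_n$ on it.

\begin{definition}
A {\it decoration} of $Y$ is a finite family of {\it marks} $(x,w)\in Y\times V$. Marks at the same point must have vectors which are independent modulo the tangent line there. Some marks are called {\it ports}. A port shares its point with no other mark, and it may carry further vectors $v_2,\dots,v_s$, such that $w,v_2,\dots,v_s$ are independent modulo the tangent line.

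The decoration is {\it coordinate} if all its vectors are among the $\gamma_j$ and no port lies at a point $\gamma_j$. We then call $j$ the {\it label} of the vector $\gamma_j$.
\end{definition}

Let $E$ be the modification of $\cN_Y$ at all the marks. Its dual is the kernel of a surjection $\cN_Y^\vee\to\bigoplus\cO_x$ with one summand for each mark. So $E$ varies flatly with the decoration, also when marks collide. At a port $x$ define $\Xi_x\subset E|_x$ by \eqref{Xi}. For a subbundle $F\subset E$ put $f_x=\dim(F|_x\cap\Xi_x)$.

For a coordinate decoration, \eqref{Split} gives $E=\bigoplus_jL_j$. The degree $d(j)$ of $L_j$ is $2$ plus the number of marks whose vector $w$ has label $j$. If $I_x$ is the set of labels of all the vectors of a port $x$, then $\Xi_x=\bigoplus_{j\in I_x}L_j|_x$. Write $a_+=\max(a,0)$.

\begin{proposition}\label{Test}
Fix a coordinate decoration, with its numbers $d(j)$ and sets $I_x$. The following holds for all decorations in a neighbourhood of it. For every subbundle $F\subset E$ of rank $k$ there is a set $J\subset[n]$ with $|J|=k$ and
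\begin{equation}\label{TestIneq}
\deg F\leq\sum_{j\in J}d(j)-\sum_{\text{ports }x}\bigl(f_x-|J\cap I_x|\bigr)_+.
\end{equation}
\end{proposition}

\begin{proof}
There are finitely many possibilities for $k$ and the numbers $f_x$, so we may fix them. Let $e$ be the maximum over $J$ of the right side of \eqref{TestIneq}. Consider the subsheaves $G\subset E$ of rank $k$ and degree $e+1$ such that the map $G|_x\to E|_x/\Xi_x$ has rank at most $k-f_x$ at every port. They form a closed subscheme of the relative Quot scheme. A subbundle violating \eqref{TestIneq} for all $J$ contains such a $G$. By properness it suffices to show that no such $G$ exists for the coordinate decoration.

In that case the torus $(\mathbb{C}^*)^n$ acts on $\bigoplus L_j$ and preserves every $\Xi_x$. If some $G$ exists, Borel's fixed point theorem gives an invariant one,
\[ G=\bigoplus_{j\in J}L_j(-D_j), \]
with $|J|=k$ and the $D_j$ effective. The rank condition at $x$ forces at least $f_x-|J\cap I_x|$ of the $D_j$ to contain $x$. Hence $\deg G\leq e$, a contradiction.
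\end{proof}

\section{Curves of large degree}\label{Degree}

When the degree is large compared with the genus, we can afford to spend a multiple of $r$ on each of a few cycles of the dual graph. This makes the gluing around these cycles general.

\begin{theorem}\label{LargeDegree}
Let $r\geq6$, $g\geq2$ and $d\geq g+20r$. Then the general Brill--Noether curve has stable normal bundle.
\end{theorem}

Let $R$ be a rational normal curve with two distinct points $p,q$. Modify $\cN_R$ at $p$ and $q$ towards vectors $w_p$ and $w_q$. At $2n-1$ further points $x_i$ adjoin $\sigma_{v_i}/t^2$, for vectors $v_i$. The resulting bundle $E$ has degree $6n$, and its fibres at $p$ and $q$ do not depend on the $(x_i,v_i)$. If $E\cong\cO(6)^n$, a trivialization of $E(-6)$ gives an isomorphism $E|_p\to E|_q$. It is well defined up to a scalar, and we call it the {\it holonomy}.

\begin{lemma}\label{Holonomy}
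Let $w_p,w_q$ be general. Then $E\cong\cO(6)^n$ for general $(x_i,v_i)$, and the holonomy is a dominant function of the $(x_i,v_i)$.
\end{lemma}

\begin{proof}
It is enough to find one choice of all the data for which $E\cong\cO(6)^n$ and the differential of the holonomy in the $(x_i,v_i)$ is surjective. Take general points $\gamma_1,\dots,\gamma_n\in R$ and general $x_i$. Let $w_p=w_q=\gamma_1$. Let one $v_i$ be $\gamma_1$, and let two of them be $\gamma_j$ for each $j\geq2$. By \eqref{Split}, $E$ is a sum of line bundles of degree $6$.

Choose a coordinate $t$ on $R$ in which all these points are finite. A basis of $E(-6\infty)$ is given by $s_j=\phi_j\sigma_{\gamma_j}$, where $1/\phi_j$ is the monic sextic defining the divisor of allowed poles. In particular $(t-\gamma_j)^2$ divides $1/\phi_j$.

Fix $l\in[n]$ and a point $x=x_i$ with $v_i=\gamma_l$. Moving $x$ changes only the $l$-th diagonal entry of the holonomy. The logarithmic derivative of this entry is $\pm2\bigl((q-x)^{-1}-(p-x)^{-1}\bigr)\neq0$.

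Next replace $v_i$ by $\gamma_l+\epsilon\gamma_j$, where $j\neq l$. This replaces $s_l$ by $s_l+\epsilon us_j$, where
\[ u=\alpha(t-x)^{-2}+\beta(t-x)^{-1},\qquad\alpha\neq0, \]
is the polar part of $\phi_l/\phi_j$ at $x$. The other basis vectors are unchanged. So the holonomy changes in the single entry $(j,l)$, by $\pm\epsilon(u(q)-u(p))$. This vanishes only when $\beta/\alpha=-(p-x)^{-1}-(q-x)^{-1}$. But $\beta/\alpha$ is $2/(x-\gamma_j)$ plus terms not involving $\gamma_j$, and $\gamma_j$ is general. Thus the image of the differential contains all matrix units.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LargeDegree}]
Let $g_0=\min(g,6)$. Take a general rational curve $Y$ of degree at least $r$. For $i=1,\dots,g_0$ attach a general rational normal curve $R_i$ at two general points $p_i,q_i\in Y$. To each $R_i$ attach $2n-1$ general lines, each at one point. If $g>6$, also attach to $Y$ at one point a general nonspecial curve $Z$ of genus $g-6$ and degree $g-6+r$, in general position. Each $R_i$ with its lines has degree $3r-3$. As $d\geq g+20r$, we can choose $\deg Y$ so that the union $X$ has degree $d$. It has genus $g$. Starting from $Z$, or from $Y$ if $g\leq 6$, Lemma \ref{Attach} shows that $X$ is a Brill--Noether curve.

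The bundle $E_0=\cN_X|_Y$ is balanced, since $\cN_Y$ is balanced and a modification in a general direction preserves this. It does not depend on the lines. The tangent lines of $Y$ at $p_i,q_i$ are general with respect to $R_i$. So by Lemma \ref{Holonomy} the bundles $E_i$ on the $R_i$ defined by the lines are isomorphic to $\cO(6)^n$, and their holonomies $\theta_i$ are general and independent.

Let $F$ be a system of rank $k$, where $0<k<n$. Let $F_i$ be the saturation of $F_{R_i}$ in $E_i$. Its degree is $\deg F_{R_i}+\sum f_x$, the sum being over the nodes on the lines. By Lemma \ref{Line}, the curve $R_i$, its lines and their nodes together contribute at most $\deg F_i$ to $\deg F$. A subbundle of $\cO(6)^n$ of degree $6k-c$ contains $\cO(6)^{k-c}$ if $c\leq k$. Hence $\dist(\theta_iF_i|_{p_i},F_i|_{q_i})\leq 6k-\deg F_i$. The triangle inequality gives
\[ \deg F_i-\delta_{p_i}-\delta_{q_i}\leq 6k-c_i,\qquad c_i=\dist(\theta_iF_Y|_{p_i},F_Y|_{q_i}). \]

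We now use the classical dimension count for subbundles of a general bundle, as in \cite{La}. Put $e=\deg F_Y$. As $E_0$ is balanced, $H^1(\Hom(G,E_0/G))=0$ for every subbundle $G$. So those of rank $k$ and degree $e$ form a family of dimension $k\deg E_0-ne+k(n-k)$. For a fixed subbundle, prescribing $c_i$ imposes $(k-c_i)(n-k-c_i)\geq k(n-k)-nc_i$ conditions on $\theta_i$. Since the $\theta_i$ are general,
\[ e-\sum_ic_i\leq\frac kn\deg E_0-(g_0-1)\frac{k(n-k)}n. \]

If $g\leq6$ this gives $\deg F<k\mu$. If $g>6$, then $\deg F_Z\leq\frac kn\deg\cN_X|_Z+\kappa+1$ by \eqref{Near}, since $Z$ has only one node. As $k(n-k)/n\geq\kappa/2$, we get
\[ \deg F\leq k\mu-\tfrac52\kappa+\kappa+1<k\mu. \]
Proposition \ref{RR} finishes the proof.
\end{proof}

\section{Curves of large genus}\label{LargeGenus}

When $\rho$ is small there are too few parameters to make any gluing general. We shall instead use lines which join two different components, and compare the local dimensions at their two ends.

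\subsection{Definitions}
Throughout, $r$ and $g/r$ are larger than suitable absolute constants, and $\rho\geq0$. Define $h$, $a$ and $a'$ by
\[ g=(h+5)(r+1)+a,\quad 0\leq a\leq r,\qquad d=(h+6)r+a+a'. \]
Then $\rho=a+(r+1)a'$, so $a'\geq0$. Fix a rank $k$ with $0<k<n$. The curve we construct depends on $k$ through the numbers
\[ m=\begin{cases}\lceil(r+2)/3\rceil&\text{if }k\leq n/2,\\ \lfloor(r+2)/3\rfloor&\text{if }k>n/2,\end{cases}\qquad m'=r+2-2m. \]
Thus $0\leq m-m'\leq2$ in the first case, and $0\leq m'-m\leq2$ in the second.

The curve $X$ has the following components.
\begin{itemize}
\item[1.] Six rational normal curves $B_1,\dots,B_6$, the {\it bases}. Each $B_{i+1}$ is attached to $B_i$ at $r+2$ points.
\item[2.] $h$ {\it combs}. For each comb choose $r+2$ points
\[ p_1,q_1,\dots,p_m,q_m,\ y_1,\dots,y_{m'} \]
on the bases, scaled to have sum zero. The comb is the curve obtained from \eqref{Param} by pinching the pairs $\{p_i,q_i\}$. It consists of the lines $p_iq_i$, called {\it teeth}, and a {\it spine}. The spine is a rational normal curve through the points $e_i=p_i+q_i$ and $y_j$ in their span. The $y_j$ are the {\it feet}. The teeth of each comb are divided as evenly as possible into three classes, joining $B_1$ to $B_2$, $B_3$ to $B_4$, and $B_5$ to $B_6$. Its feet are divided as evenly as possible among the six bases.
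\item[3.] $a$ lines joining $B_1$ to $B_2$, the {\it chords}.
\item[4.] $a'$ lines attached to $B_1$ at one point, the {\it tails}.
\end{itemize}
These choices form an irreducible family, and we take a general member. It has degree $d$ and genus $g$. It is a limit of curves in which each comb is replaced by a rational normal curve through the same points. So it is a Brill--Noether curve by Lemma \ref{Attach}.

A node where a line meets a base is a {\it port}. Teeth and chords have two ports, and tails have one. Put $c_x=1/2$ for a port of a tooth or chord, and $c_x=1$ for the port of a tail. The independence assumed in Lemma \ref{Line}, and the transversality of the branches at each node, will follow from the specializations in the proof of Proposition \ref{Bases}.

We also need an expander. By \cite{Bo} there is a constant $\eta>0$ such that for every large $n$ there is a $4$-regular graph $G$ on $[n]$ in which at least $\eta\min(|J|,n-|J|)$ edges leave each set $J$ of vertices.

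\subsection{Statements}

\begin{theorem}\label{Genus}
There are absolute constants $r_0$, $K_0$ and $c>0$ with the following property. Let $r\geq r_0$, $g\geq K_0r$ and $\rho\geq0$, and let $C$ be a general Brill--Noether curve. Then every subbundle $F\subset\cN_C$ of rank $k$, with $0<k<n$, satisfies
\[ \deg F\leq k\mu-c\,\frac gr\,\min(k,n-k). \]
In particular the normal bundle of $C$ is stable.
\end{theorem}

\begin{example}
For $k$ general points $x_i\in C$ the sections $\sigma_{x_i}$ generate a subbundle of rank $k$ and degree at least $2k$. If $d\leq2g$, then $k\mu-2k\leq 6gk/n$. So for $d\leq 2g$ and $k\leq n/2$ the last term in Theorem \ref{Genus} is best possible up to the constant $c$.
\end{example}

\begin{theorem}\label{Main}
There is an absolute constant $K$ such that the general Brill--Noether curve of genus $g\geq2$ and degree $d\geq Kr$ in $\PP^r$ has stable normal bundle.
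\end{theorem}

\begin{proof}
We may assume $r_0\geq6$. Let $r\geq r_0$ and $d\geq(K_0+20)r$. If $g\geq K_0r$ we apply Theorem \ref{Genus}. Otherwise $d\geq g+20r$, and we apply Theorem \ref{LargeDegree}. For each $r<r_0$ only finitely many pairs $(d,g)$ with $g\geq2$ fail stability, by \cite{CS}. Enlarging $K$ excludes them.
\end{proof}

\begin{corollary}
There is an absolute constant $K_1$ such that the general Brill--Noether curve has stable normal bundle whenever $h^1(\cO_C(1))\geq K_1$.
\end{corollary}

\begin{proof}
For a general special Brill--Noether curve $h^1(\cO_C(1))=g-d+r$. So $\rho\geq0$ gives $g\geq K_1(r+1)$ and $d\geq rg/(r+1)\geq K_1r$.
\end{proof}

Theorem \ref{Genus} will follow from two estimates on the curve $X$, one for the spines and one for the bases.

\begin{proposition}\label{Spines}
Let $Z$ be a spine. Every subbundle $F\subset\cN_X|_Z$ of rank $k$ satisfies
\[ \deg F\leq\frac kn\deg\cN_X|_Z+\frac{2\kappa}n. \]
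\end{proposition}

\begin{proposition}\label{Bases}
There are integers $d_Y(j)$ for each base $Y$ and each $j\in[n]$, and sets $I_x\subset[n]$ for each port $x$, with the following properties.
\begin{itemize}
\item[1.] $\sum_jd_Y(j)\leq\deg\cN_X|_Y$, and $|I_x|$ is the number of nodes on the line through $x$.
\item[2.] For each subbundle $F\subset\cN_X|_Y$ of rank $k$ there is a set $J\subset[n]$ with $|J|=k$ and
\[ \deg F\leq9+\sum_{j\in J}d_Y(j)-\sum_{\text{ports }x\in Y}\bigl(f_x-|J\cap I_x|\bigr)_+. \]
\item[3.] For each $Y$ the weights
\[ W_Y(j)=d_Y(j)+\sum_{x\in Y,\ j\in I_x}c_x \]
differ from each other by at most $2$.
\item[4.] For all sets $J_1,J_2\subset[n]$ of size $k$,
\[ \sum\bigl|\,|J_1\cap I_p|-|J_2\cap I_q|\,\bigr|\geq\eta\Bigl(\frac h{40}-1\Bigr)\kappa, \]
where the sum is over the teeth with ports $p\in B_1$ and $q\in B_2$.
\end{itemize}
\end{proposition}

\subsection{The proofs}
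Each estimate concerns one component and is an open condition. We may therefore check it by specializing the rest of $X$, and we may use a different specialization for each component. Only the points and tangent directions which the given component sees have to converge.

In each case we let all five sets of nodes between consecutive bases become one set $\Gamma$ of $r+2$ points. The bases are then arbitrary rational normal curves through $\Gamma$, and they can be pinched independently of each other.

\begin{proof}[Proof of Proposition \ref{Spines}]
Let $\Pi\subset V$ be the span of $Z$. It has codimension $m$, and $q_1,\dots,q_m$ give a basis of $V/\Pi$. By \eqref{Split}, applied in the span of $Z$, there is an exact sequence
\[ 0\to\cO(2)^{n-m}\to\cN_Z\to(V/\Pi)\otimes\cO\to0. \]
The bundle $\cN_X|_Z$ is the modification of $\cN_Z$ at each $e_i$ towards $q_i$, and at each $y_j$ along the tangent line of a base. So it has degree $2n+m'-m$.

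Put $m_0=\min(m,m')$. Let $E$ be the bundle obtained by using the modifications at all the $e_i$ and at $y_1,\dots,y_{m_0}$. Specialize the $r+2$ attaching points of the comb to the points of $\Gamma$. For each $j\leq m_0$, pinch the pair $\{y_j,q_j\}$ on the base which carries the foot $y_j$. The modification at $y_j$ is then towards $q_j$. So $E$ specializes to an extension of $\cO(2)^{m_0}\oplus\cO(1)^{m-m_0}$ by $\cO(2)^{n-m}$.

If $k\leq n/2$, then $m_0=m'$ and $E=\cN_X|_Z$. By semicontinuity its summands have degree at most $2$. Hence $\deg F\leq2k$, while $\deg\cN_X|_Z\geq2n-2$.

If $k>n/2$, then $E\cong\cO(2)^n$, and $E$ is a subsheaf of $\cN_X|_Z$ of full rank. Hence the quotient by $F$ has degree at least $2(n-k)$, while $\deg\cN_X|_Z\leq2n+2$. In both cases the inequality follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Bases}]
Fix a base $Y=B_i$. Its nodes define a decoration. At the port $p$ of a tooth with nodes $p,q,e$, the three vectors are $q$, a point on the tangent line of the other base at $q$, and a point on the tangent line of the spine at $e$. A chord has the first two of these vectors, and a tail has one general vector. We specialize to a coordinate decoration, keeping $Y$ and the ports and feet on $Y$ fixed.

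\medskip
\noindent{\it Step 1: the labels which can be reached.}
Consider a comb. Call a node of its spine {\it relevant} if it is a foot on $Y$ or lies on a tooth meeting $Y$. There are at most $\lceil m/3\rceil+\lceil m'/6\rceil$ relevant nodes, and at least $m'-\lceil m'/6\rceil$ feet on the other bases. As $r$ is large, we can give each relevant node its own {\it partner} among the latter feet. Pinch each relevant node with its partner on the spine. The tangent line of the spine at a relevant node then passes through the partner. After doing this for all combs, the decoration depends only on the bases, on the points chosen on them, and on the tails.

Now let $\Gamma=\{\gamma_1,\dots,\gamma_{r+2}\}\subset Y$ be disjoint from the ports and feet. Move each partner, and each far end $q$ of a tooth or chord, to a point $\gamma_j$ with $j\in[n]$ of our choice. Also move the vector of each tail to such a point. On $B_{i-1}$ pinch the pairs $\{2,3\},\{4,5\},\dots$ of indices in $[n]$. On every other base different from $Y$ pinch the pairs $\{1,2\},\{3,4\},\dots$ in $[n]$. On each of these bases at least $n-2$ indices are paired.

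At most $9$ of the nodes joining $Y$ to the neighbouring bases go to points $\gamma_u$ which are unpaired on the neighbour. We discard the corresponding modifications. This lowers the degree of a subbundle by at most $9$ and changes nothing at the ports. The other such nodes become marks at $\gamma_u$ with label $u-1$ or $u+1$. Two marks at the same point have different labels, and each label occurs at most twice.

The remaining labels are as follows.
\begin{itemize}
\item A foot or a tail has one label, which is arbitrary.
\item A chord has labels $(u,u^*)$. Here $u$ is any index which is paired on the base at its other end, and $u^*$ is the index paired with it.
\item A tooth has labels $(u,u^*,l)$, with $u,u^*$ as for a chord and with $l\notin\{u,u^*\}$ arbitrary.
\end{itemize}
Any such choice gives a coordinate decoration which is a limit of the decorations coming from $X$. Let $d_Y(j)$ and $I_x$ be its data. Property 1 is clear, and property 2 follows from Proposition \ref{Test}.

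\medskip
\noindent{\it Step 2: the labels of the teeth.}
Let $M$ be the number of teeth meeting $Y$. As $r$ is large, $M\geq hn/10$, and $Y$ carries at least $2M/5$ feet. For $B_1$ and $B_2$ the number $M$ is the same, and we put $s=\lfloor M/4n\rfloor\geq h/40-1$. The graph $G$ has $2n$ edges. Group $4ns$ of the teeth joining $B_1$ to $B_2$ into $2ns$ {\it twins}, $s$ for each edge of $G$.

We choose the third labels first. On $B_1$ give the two teeth of a twin the two endpoints of its edge. On $B_2$ give them the same third label, using each index for $2s$ twins. Spread the third labels of all remaining teeth evenly over $[n]$, on every base. On each base, each index is then a third label at most $M/n+4$ times.

Next go through the twins and the single teeth on $Y$ one at a time. Choose a first label $u$, common to both teeth of a twin, such that $u$ and $u^*$ avoid the third labels concerned. At least $n-6$ indices are allowed, and we take one which has been used least often so far. Each index is then a first label at most $M/(n-6)+2$ times.

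Consider a twin with ports $p,p'\in B_1$ and $q,q'\in B_2$. Then $I_q=I_{q'}$, while $I_p$ and $I_{p'}$ differ only in their third labels. If the edge of the twin leaves $J_1$, then $|J_1\cap I_p|$ and $|J_1\cap I_{p'}|$ differ by one. So the twin contributes at least $1$ to the sum in property 4. At least $s\eta\kappa$ twins do so, which proves that property.

\medskip
\noindent{\it Step 3: balancing the weights.}
Spread the first labels of the chords evenly. Since $a\leq r$, each index is used at most twice. A tooth adds $3/2$, $1/2$ and $1/2$ to the weights of its three labels, and a chord adds $3/2$ and $1/2$. Together with the marks from neighbouring bases, the labels chosen so far give each index weight at most
\[ 2+\frac{5M}{2(n-6)}+12. \]
A foot adds $1$ to the weight of its label, and a tail adds $2$. So the final average weight will be at least $2+(5/2+2/5)M/n$. For $n\geq100$ and $h\geq500$, no weight so far exceeds this final average.

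Now label the feet and tails one at a time, always with an index of least current weight. Consider an index of maximal final weight. If it received a foot or a tail, its weight exceeds the minimum by at most $2$. If it did not, its weight is at most the average, and so all weights are equal. This proves property 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Genus}]
Let $F$ be a system of rank $k$ on $X$. For each base $Y$ let $J_Y$ be the set given by property 2 for $F_Y$. For a port $x\in Y$ put $\nu_x=|J_Y\cap I_x|$.

Let $L$ be a line of $X$. Lemma \ref{Line} applies at each of its ports. So $L$ and its nodes contribute at most $\min_xf_x$ to $\deg F$, where $x$ runs through the ports of $L$. Since $f_x-(f_x-\nu_x)_+\leq\nu_x$,
\[ \min_xf_x-\sum_x(f_x-\nu_x)_+\leq\min_x\nu_x. \]
Add these inequalities to those of property 2, and drop the terms $-\delta_x$ at the other nodes. This gives
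\[ \deg F\leq54+\sum_Y\sum_{j\in J_Y}d_Y(j)+\sum_L\min_{x\in L}\nu_x+\sum_Z\deg F_Z, \]
where $Z$ runs through the spines. For a line with two ports,
\[ \min(\nu_p,\nu_q)=\tfrac12(\nu_p+\nu_q)-\tfrac12|\nu_p-\nu_q|. \]
By property 4 we obtain
\[ \deg F\leq54+\sum_Y\sum_{j\in J_Y}W_Y(j)+\sum_Z\deg F_Z-\frac\eta2\Bigl(\frac h{40}-1\Bigr)\kappa. \]

By property 3, applied to $J_Y$ or to its complement,
\[ \sum_{j\in J_Y}W_Y(j)\leq\frac kn\sum_{j\in[n]}W_Y(j)+2\kappa. \]
The degree of $\cN_X$ on a line is the number of nodes on that line. So by property 1 the sum of all the weights is at most the degree of $\cN_X$ on the bases and lines together. Using Proposition \ref{Spines} for the $h$ spines, we get
\[ \deg F\leq k\mu+54+12\kappa+\frac{2h\kappa}n-\frac\eta2\Bigl(\frac h{40}-1\Bigr)\kappa. \]
If $n\geq640/\eta$ and $h$ is larger than a constant depending only on $\eta$, the right side is at most $k\mu-\eta h\kappa/160$. Finally $h\geq g/2r$ when $r$ and $g/r$ are large. Proposition \ref{RR} gives the theorem with $c=\eta/320$.
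\end{proof}

\begin{remark}
Since $\rho\geq0$ implies $g\leq d(r+1)/r$, Theorem \ref{Main} leaves $O(r^2)$ pairs $(d,g)$ undecided for each $r$. These include the canonical curves and the linearly normal curves with $g<r$. We have made no attempt to optimize the constant $K$, and the one given by our proof is large. Fewer bases and a better choice of labels would lower it. It would be interesting to know whether the argument can be made to reach all special curves, for which $g\geq r+1$.
\end{remark}

\end{document}
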